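\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Proposition}{Proposition}
\newtheorem{Remark}[Proposition]{Remark}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\arsinh}{arsinh}

\title{Trans-series at spatial infinity, inelasticity of kink collisions and rigidity of the sine-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A collision of two kinks of the equation $\phi_{tt}-\phi_{xx}+V'(\phi)=0$ is elastic if the solution converges exponentially to two kinks, with the same pair of velocities, in both directions of time. We prove that the $\phi^4$ and $\phi^6$ models have no elastic collision, at any speed.

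For a real analytic potential with nondegenerate vacua we prove that, if the kink--antikink and antikink--kink collisions are each elastic for infinitely many speeds, then the equation is sine-Gordon.

An elastic solution is shown to be represented by a trans-series in only two exponentials, in two different ways. Comparison of the representations forces the kinks to be reflectionless. Speeds close to that of light are treated by Borel summation.
\end{abstract}

\section{Introduction and main results}

We consider the scalar field equation
\begin{equation}\label{eq}
\phi_{tt}-\phi_{xx}+V'(\phi)=0,\qquad (t,x)\in\RR^2 .
\end{equation}
The potential $V$ is smooth and nonnegative, and $V''>0$ at its zeros. The zeros are called vacua, and $m_a=\sqrt{V''(a)}$ is the mass of the vacuum $a$. Two consecutive vacua $a,b$, in either order, are joined by a kink $K_{ab}$. This is the monotone solution of $K''=V'(K)$ with $K(-\infty)=a$ and $K(+\infty)=b$; it is unique up to translation.

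The usual examples are the $\phi^4$ model, $V=\frac18(1-\phi^2)^2$, the $\phi^6$ model, $V=\frac12\phi^2(1-\phi^2)^2$, and the sine-Gordon model,
\begin{equation}\label{sg}
V(\phi)=m^2\beta^{-2}\bigl(1-\cos\beta(\phi-a)\bigr),\qquad m,\beta>0 .
\end{equation}

We describe a collision in the frame where the velocities are $\pm v$, $0<v<1$. Put
\[
v=\tanh(\theta/2),\qquad y_\pm=x\cosh(\theta/2)\pm t\sinh(\theta/2).
\]
Let $b$ and $b'$ be vacua, each consecutive to both $a$ and $c$; the cases $a=c$ and $b=b'$ are allowed. An incoming and an outgoing pair of kinks are given by
\begin{equation}\label{H}
H^-=K_{ab}(y_-)+K_{bc}(y_+)-b,\qquad H^+=K_{ab'}(y_+)+K_{b'c}(y_-)-b',
\end{equation}
where each kink may be translated arbitrarily. Chen and Jendrej \cite{CJ} constructed the pure multi-kink solutions of (\ref{eq}), those which converge exponentially to such a configuration in one direction of time. We ask whether a solution can be pure in both directions.

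An \emph{elastic collision of type $(a,b,c)\to(a,b',c)$ and speed $v$} is a global finite energy solution such that, for some $\delta>0$,
\begin{equation}\label{el}
\|\phi-H^\pm\|_{H^1(\RR)}+\|\partial_t(\phi-H^\pm)\|_{L^2(\RR)}=O(e^{-\delta|t|})\qquad(t\to\pm\infty).
\end{equation}
When the four kinks have the same rest energy, as in the three examples, the outgoing velocities are forced to be $\pm v$ by conservation of energy and momentum.

For sine-Gordon all collisions are elastic (see Section~\ref{example}). It is generally expected that this property singles out (\ref{sg}), and numerical experiments on other models show radiation \cite{CSW}. The effect can be very small. For the $\phi^6$ model, Moutinho \cite{Mo} proved that in a slow kink--kink collision the change of speed and the energy of the remainder are smaller than every power of $v$. No expansion in powers of $v$ can therefore decide whether they vanish. The threshold case of zero asymptotic velocities is studied in \cite{JKL}, and fast collisions are treated by a formal expansion in \cite{ALY}.

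Inelasticity has been proved for generalized KdV equations by Martel and Merle \cite{MM1,MM2} and by Mu\~noz \cite{Mu}, and for the critical wave equation in five dimensions \cite{MM3}. For the related question of breathers see \cite{Ki,De,GGSZ}. To our knowledge, inelasticity at all speeds was not known for any equation (\ref{eq}), nor was a characterization of (\ref{sg}) by its collisions.

We use the condition
\begin{equation}\label{M}
m_b+m_{b'}\ge\max(m_a,m_c).
\end{equation}
It holds whenever $m_b\ge m_a,m_c$. It also holds for all collisions if the masses of the model differ by a factor of at most two.

\begin{Theorem}\label{T1}
Assume (\ref{M}). If there is an elastic collision of type $(a,b,c)\to(a,b',c)$, at any speed, then
\[
m_a=m_b=m_{b'}=m_c\qquad\text{and}\qquad (a-b)(b'-c)>0 .
\]
\end{Theorem}

For $a=c$ the inequality says that $b$ and $b'$ lie on opposite sides of $a$. Thus the kink and the antikink must pass through each other. The $\phi^4$ model has only two vacua, of equal mass, so this is impossible there. In the $\phi^6$ model (\ref{M}) always holds, and consecutive vacua have masses $1$ and $2$. We obtain:

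\begin{Corollary}\label{C1}
The $\phi^4$ and $\phi^6$ models have no elastic collision, of any type and at any speed $v\in(0,1)$.
\end{Corollary}

The potentials which pass the test of Theorem~\ref{T1}, periodic ones for instance, are covered by the next result.

\begin{Theorem}\label{T2}
Fix a type $(a,b,c)\to(a,b',c)$ satisfying (\ref{M}). Let $E\subset(0,1)$ be the set of speeds at which there is an elastic collision of this type.

i) If $E$ has an accumulation point in $[0,1)$, then $V$ is given by (\ref{sg}) on the smallest interval containing $a,b,b',c$.

ii) If $V$ is real analytic and $E$ is infinite, then $V$ is given by (\ref{sg}) on $\RR$.
\end{Theorem}

Given two consecutive vacua, we may always name them so that $m_a\le m_b$. Then (\ref{M}) holds with $c=a$, for both possible values of $b'$. The following statement therefore places no restriction on the masses of the model.

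\begin{Corollary}\label{C2}
Let $V$ be real analytic and not of the form (\ref{sg}). Let $a,b$ be consecutive vacua with $m_a\le m_b$. Then the kink--antikink collision $(a,b,a)$ is elastic for at most finitely many speeds. In particular, all sufficiently slow and all sufficiently fast collisions of this kind are inelastic.
\end{Corollary}

The method has parallels in Costin's work on irregular singular points of ordinary differential equations \cite{Co}. There the equation is turned into a Volterra convolution equation, which is contractive in exponentially weighted norms. Free constants enter only at zeros of the symbol, and each decaying solution corresponds to one trans-series, whose higher terms solve linear equations. Identities follow by comparing two representations of the same solution. Our treatment of (\ref{eq}) resembles this scheme, with $x=\pm\infty$ as the singular points. The convolution equation of Section~\ref{borel} is solved as in \cite{Co}.

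Several other ingredients are borrowed. The idea of contradicting elasticity through the tail of the solution is due to Martel and Merle \cite{MM2}. Lemma~\ref{rellich} is a statement of Rellich type; compare \cite{Ho}. Series in two exponentials, and their poles in a parameter, were used for breathers by Kichenassamy \cite{Ki}.

The results have the following limits. The exponential rate in (\ref{el}) is part of the definition, and we do not discuss slower convergence. We do not treat types which violate (\ref{M}). We do not know whether the finite set in Corollary~\ref{C2} can be nonempty, and we give no lower bound for the radiated energy.

\section{Proofs and further results}

\subsection{Outline of the proofs of the main results}

We first find the rate at which $\phi$ approaches the kinks. To the right of all the kinks, the Laplace transform of $\phi$ could have poles along the zero set of the symbol. The absence of radiation removes a part of them, and analytic continuation removes the rest, except for the two which describe the tails of the rightmost incoming and outgoing kinks.

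These two tails generate a formal trans-series. Using $x$ as the evolution variable, we show that it represents $\phi$ all the way to the left incoming kink. This gives Theorem~\ref{T1}. A second trans-series is obtained from $x=-\infty$, and the two must agree between the kinks. The resulting conditions depend analytically on $\cosh\theta$, and are Borel summable at $\cosh\theta=\infty$.

\emph{Where the proofs are.} The trans-series representation is Proposition~\ref{rep}, and Theorem~\ref{T1} is proved directly after it. Theorem~\ref{T2}~i) follows from Proposition~\ref{refl1} and Lemma~\ref{rigid}. Part ii) uses in addition Propositions~\ref{sum} and~\ref{refl2}.

We write $\Box=\partial_t^2-\partial_x^2$, and $\partial$ for first derivatives. An elastic solution is continuous and bounded on $\RR^2$. Constants may depend on the solution.

\begin{Remark}\label{kink}
i) Near an end where it tends to the vacuum $e$, a kink $K(y)$ is a smooth function of $e^{-m_e|y|}$, with nonzero derivative at $0$. This function is analytic if $V$ is.

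ii) The operator $L=-\partial_y^2+V''(K)$ is nonnegative.
\end{Remark}

Indeed, integration of $|K'|=\sqrt{2V(K)}$ shows that $m_e|y|+\log|K-e|$ is a smooth function of $K$, which gives i). Part ii) holds because $K'$ solves $LK'=0$ and has no zero.

\subsection{The solution near the world lines of the kinks}

Let $\phi$ be an elastic collision. We write $K_1=K_{ab}(y_-)$ and $K_2=K_{bc}(y_+)$ for the incoming kinks, and $K_3=K_{b'c}(y_-)$ for the right outgoing kink.

\begin{Lemma}\label{rate}
Let $w=\phi-H^-$ and $\rho=2m_b\sinh(\theta/2)$. Then $|w|+|\partial w|=O(e^{\rho t})$ as $t\to-\infty$, uniformly in $x$. The corresponding estimate, with $m_{b'}$, holds for $\phi-H^+$ as $t\to+\infty$.
\end{Lemma}

\begin{proof}
We may assume $\delta\le\rho$. Since $V'(b)=0$,
\[
V'(H^-)-V'(K_1)-V'(K_2)=O(|K_1-b|\,|K_2-b|)=O(e^{m_b(y_+-y_-)})=O(e^{\rho t}).
\]
Therefore
\begin{equation}\label{weq}
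\Box w+V''(H^-)w=O(e^{\rho t})+O(w^2).
\end{equation}
By (\ref{el}), $w$ and $\Box w$ are $O(e^{\delta t})$. By (\ref{par}), $w$ is half the integral of $\Box w$ over the backward light cone. Hence $w\in C^1$ and $\partial w=O(e^{\delta t})$.

We need an estimate for one kink. Let $U_j=V''(K_j)$ and $G(t)=e^{\rho t}+\epsilon e^{\delta t}$. Suppose that $g\in C^1$, that $g$ and $\partial g$ are $O(e^{\delta t})$, and that $|(\Box+U_j)g|\le G$ for $t\le T$. We claim that
\begin{equation}\label{one}
|g|+|\partial g|\le CG\qquad(t\le T),
\end{equation}
with $C$ independent of $g$, $\epsilon$ and $T$.

Fix a point $P$ and use Duhamel's formula in the rest frame of $K_j$. By finite speed of propagation, only the backward light cone of $P$ matters. Its section at time $\sigma$ before $P$ has length $2\sigma$, and on this section $t\le t(P)-e^{-\theta/2}\sigma$. Since $L\ge0$, the linear flow over time $\sigma$ has norm $O(1+\sigma)$ on $H^1\times L^2$. So the initial data contribute nothing when the initial time tends to $-\infty$, and
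\[
|g(P)|\le C\int_0^\infty(1+\sigma)\sigma^{1/2}\,G\bigl(t(P)-e^{-\theta/2}\sigma\bigr)\,d\sigma\le CG(t(P)).
\]
Then $|\Box g|\le CG$, and the bound for $\partial g$ follows from the light cone integral. This proves (\ref{one}).

Now let $\chi_1+\chi_2=1$ be smooth functions of $x/t$, constant outside a compact subinterval of $(-v,v)$, with $\chi_j=1$ on the side of $K_j$. On the support of $\chi_j$, the difference $V''(H^-)-U_j$ tends uniformly to zero as $t\to-\infty$. So do the derivatives of $\chi_j$. By (\ref{weq}),
\[
|(\Box+U_j)(\chi_jw)|\le Ce^{\rho t}+o(1)\,(|w|+|\partial w|).
\]
The number $Z_\epsilon=\sup_{t\le T}(|w|+|\partial w|)/G$ is finite. For $T$ negative enough, independently of $\epsilon$, (\ref{one}) gives $Z_\epsilon\le C+\frac12Z_\epsilon$. Let $\epsilon\to0$.
\end{proof}

\begin{Lemma}\label{ext}
For $v<v'<1$ there is $\epsilon_0>0$ such that $\phi-c=O(e^{-\epsilon_0x})$ in the cone $x\ge v'|t|$.
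\end{Lemma}

\begin{proof}
By time reversal we may take $t\le0$. Let $t_0=t-\eta x$, where $\eta>0$ is so small that $x-\eta x\ge v|t_0|+\eta x$ throughout the cone. Since $V\ge0$, the energy in $[x,\infty)$ at time $t$ is at most the energy in $[x-\eta x,\infty)$ at time $t_0$. The latter is exponentially small in $x$, by (\ref{el}). The former bounds $\int_x^\infty|\phi_x|\sqrt{2V(\phi)}$, and hence a multiple of $|\phi(t,x)-c|^2$.
\end{proof}

\subsection{The Laplace transform of a wave which does not radiate}

\begin{Lemma}\label{rellich}
Let $D$ be supported in a cone $|t|\le Cx$, and let $(\Box+m^2)D=f$ in the sense of distributions. Suppose that $e^{px}D$ and $e^{qx}f$ are in $L^2(\RR^2)$, where $0<p<q$. Then $e^{q'x}D\in L^2(\RR^2)$ for every $q'<q$.
\end{Lemma}

\begin{proof}
By scaling, take $m=1$. We may assume $q'>0$. The restriction of the Laplace transform of $f$ to the zero set of the symbol is
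\[
I(\zeta)=\iint f(t,x)\,e^{x\cos\zeta-it\sin\zeta}\,dt\,dx .
\]
Because of the support condition, $I$ is holomorphic near the set $\{\zeta\in\RR/2\pi\mathbb Z:\cos\zeta<q\}$. This set is connected. The exponential solves the homogeneous equation, so integration by parts gives $I(\zeta)=0$ when $\cos\zeta<p$. Hence $I$ vanishes on the whole set.

Let $\tilde D(\xi,x)$ and $\tilde f(\xi,x)$ be the Fourier transforms in $t$. Then
\[
-\tilde D_{xx}+\lambda^2\tilde D=\tilde f,\qquad\lambda=\sqrt{1-\xi^2}.
\]
Put $\lambda_0=(q+q')/2$. Suppose first that $\lambda\ne0$ is imaginary, or that $0<\lambda\le\lambda_0$. Then $\int e^{\pm\lambda x}\tilde f\,dx=0$. In the first case this follows by integration by parts, and in the second from $I=0$. Consequently
\[
\tilde D(\xi,x)=-\int_x^\infty\frac{\sinh\lambda(x'-x)}{\lambda}\,\tilde f(\xi,x')\,dx',
\]
since both sides solve the same equation and vanish for $x<0$. The kernel is bounded by $(x'-x)e^{\lambda_0(x'-x)}$.

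If $\lambda>\lambda_0$, then $\tilde D=(2\lambda)^{-1}e^{-\lambda|x|}*\tilde f$. In both cases Young's inequality gives $\|e^{q'x}\tilde D\|_{L^2_x}\le C\|e^{qx}\tilde f\|_{L^2_x}$, uniformly in $\xi$. Now apply Plancherel's theorem.
\end{proof}

\subsection{Correspondence with formal solutions}

We use the rest frame of $K_2$, with coordinates $y=y_+$ and $\tau=t\cosh(\theta/2)+x\sinh(\theta/2)$. Then $y_-=y\cosh\theta-\tau\sinh\theta$. Put
\[
\omega=m_c\sinh\theta,\qquad\lambda_b=\sqrt{m_b^2+\omega^2},\qquad\lambda_c=\sqrt{m_c^2+\omega^2}=m_c\cosh\theta,
\]
\[
\Lambda=e^{\omega\tau-\lambda_by}\quad(y\le0),\qquad\Lambda=e^{\omega\tau-\lambda_cy}=e^{-m_cy_-}\quad(y\ge0).
\]
By Remark~\ref{kink}, $K_3\sim c+\sum_{k\ge1}\gamma_ke^{-km_cy_-}$ as $y_-\to+\infty$. Here $\gamma_1\neq0$ has the sign of $b'-c$.

We look for a formal solution
\begin{equation}\label{formal}
K_2(y)+\sum_{k\ge1}e^{k\omega\tau}f_k(y).
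\end{equation}
With $L=-\partial_y^2+V''(K_2)$, the coefficients must solve the linear equations
\begin{equation}\label{fk}
(L+k^2\omega^2)f_k=-N_k(K_2,f_1,\dots,f_{k-1}),
\end{equation}
where $N_k(g_0,\dots,g_{k-1})$ is the coefficient of $\alpha^k$ in the Taylor expansion of $V'(g_0+\alpha g_1+\dots+\alpha^{k-1}g_{k-1})$. In particular $N_1=0$.

\begin{Lemma}\label{coef}
The system (\ref{fk}) has a solution such that
\[
f_k=e^{-k\lambda_cy}\bigl(\gamma_k+O(e^{-m_cy})\bigr)\quad(y\to+\infty),\qquad f_k=O(e^{-k\lambda_by})\quad(y\to-\infty).
\]
The first estimate may be differentiated. Moreover, $e^{\lambda_by}f_1\to A\gamma_1$ as $y\to-\infty$, with $A>0$.
\end{Lemma}

\begin{proof}
For $k=1$ take the solution which behaves like $\gamma_1e^{-\lambda_cy}$ at $+\infty$. Since $L+\omega^2$ is strictly positive, this solution has no zero and does not decay at $-\infty$. This gives $A>0$.

For $k\ge2$, the homogeneous solutions have exponential rates $\pm\sqrt{m_e^2+k^2\omega^2}$ at the end $e\in\{b,c\}$, and $\sqrt{m_e^2+k^2\omega^2}<k\lambda_e$. By induction, the right side of (\ref{fk}) is $O(e^{-k\lambda_ey})$ at that end. Variation of constants from $+\infty$ thus gives a unique solution which is $O(e^{-k\lambda_cy})$ there, and this solution obeys the stated bound at $-\infty$.

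Its leading coefficient at $+\infty$ is determined by the recursion $m_c^2(k^2-1)\gamma_k=N_k(c,\gamma_1,\dots,\gamma_{k-1})$, which is also the recursion for the tail of $K_3$. The relative error is $O(e^{-m_cy})$ because $K_2-c=O(e^{-m_cy})$.
\end{proof}

Let $\Phi_N$ be the sum (\ref{formal}) restricted to $k<N$. On $\{\Lambda\le1\}$ we have
\begin{equation}\label{res}
\Phi_N-K_2=O(\Lambda),\qquad F_N:=\Box\Phi_N+V'(\Phi_N)=O(\Lambda^N).
\end{equation}
If in addition $y\ge0$, then
\begin{equation}\label{out}
\Phi_N-K_3=O(e^{-m_cy}+\Lambda^N).
\end{equation}
For $y\ge0$, the bounds for $\Phi_N-K_2$ and $\Phi_N-K_3$ hold for first derivatives as well.

\begin{Proposition}\label{rep}
Let $\phi$ be an elastic collision with $m_b+m_{b'}\ge m_c$. Then, for every $N\ge1$,
\[
\phi=\Phi_N+O(\Lambda^N)\qquad\text{uniformly on }\{\Lambda\le1\}.
\]
\end{Proposition}

\begin{proof}
It is enough to treat large $N$. The difference $d=\phi-\Phi_N$ satisfies
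\begin{equation}\label{deq}
\Box d+Qd=-F_N,\qquad Q=\int_0^1V''(\Phi_N+\sigma d)\,d\sigma .
\end{equation}

\emph{Step 1: choice of a frame and of a cone.}
Let $\mu_-=\min(m_b/m_c,1)$ and $\mu_+=\min(m_{b'}/m_c,1)$. Then $\mu_-+\mu_+\ge1$. Since $\arsinh$ is strictly subadditive on $(0,\infty)$, we can write
\[
\theta=\xi_-+\xi_+,\qquad0<\sinh\xi_\pm<\mu_\pm\sinh\theta .
\]
Let $(\tilde t,\tilde x)$ be the Lorentz frame in which $K_2$ has velocity $-\tanh\xi_-$. In this frame $K_3$ has velocity $\tanh\xi_+$. Let
\[
\Gamma=\{\tilde x\ge\max(-v_-\tilde t,\,v_+\tilde t)\},
\]
with $v_\pm<1$ slightly larger than $\tanh\xi_\pm$. On $\Gamma$ the functions $x$, $y_+$ and $y_-$ are comparable to $\tilde x$. By Lemma~\ref{ext}, there is $\epsilon_0>0$, independent of $N$, such that
\begin{equation}\label{weak}
|d|+|Q-m_c^2|+\Lambda=O(e^{-\epsilon_0\tilde x})\quad\text{on }\Gamma .
\end{equation}

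We claim that, for suitable $v_\pm$ and large $N$, there is $q>m_c$ such that
\begin{equation}\label{edge}
|d|+|\partial d|=O(e^{-q\tilde x})
\end{equation}
at points of $\Gamma$ within bounded distance of its edges.

Near the lower edge write $d=w+(K_1-b)-(\Phi_N-K_2)$. The three terms and their derivatives are bounded by multiples of $e^{\rho t}$, $e^{-m_by_-}$ and $e^{-m_cy_-}$, by Lemma~\ref{rate} and (\ref{res}). On the world line of $K_2$, at proper time $-\sigma$, these three functions are $O(e^{-m_c\mu_-\sigma\sinh\theta})$, while $\tilde x=\sigma\sinh\xi_-+O(1)$. So along this line they decay in $\tilde x$ at a rate larger than $m_c$. They are exponentials of linear functions, so the same is true along the edge if $v_-$ is close to $\tanh\xi_-$.

Near the upper edge we argue in the same way with $H^+$, $K_3$ and (\ref{out}). There is the additional term $\Lambda^N$, which is harmless for large $N$ by (\ref{weak}). This proves (\ref{edge}).

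\emph{Step 2: decay faster than any free wave.}
Let $\chi$ be a cutoff with bounded derivatives, supported in $\Gamma$ and equal to $1$ on a translate $\Gamma_1$ of $\Gamma$ to the right. Put $D=\chi d$. Then
\[
(\Box+m_c^2)D=[\Box,\chi]d-(Q-m_c^2)D-\chi F_N .
\]
For large $N$ the first and third terms on the right are $O(e^{-q\tilde x})$. By (\ref{weak}), $e^{p\tilde x}D\in L^2$ for some $p>0$. Whenever this holds, Lemma~\ref{rellich} shows that it holds for every exponent smaller than $\min(q,p+\epsilon_0)$. After finitely many steps, $e^{q'\tilde x}D\in L^2$ for all $q'<q$.

\emph{Step 3: the Volterra equation.}
For a point $P=(\tau,y)$ let $W_P=\{(\tau',y'):|\tau'-\tau|\le y'-y\}$. This wedge does not depend on the frame. It lies in $\Gamma_1$ if $P\in\Gamma_1$, and $W_P\setminus\Gamma_1$ is bounded for every $P$. Also $\Lambda\le\Lambda(P)$ on $W_P$. By (\ref{par}), (\ref{deq}) and (\ref{weak}),
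\begin{equation}\label{vol}
d(P)=\frac12\iint_{W_P}(Qd+F_N)\qquad(\Lambda(P)\le1).
\end{equation}
With $\lambda_*=\min(\lambda_b,\lambda_c)>\omega$, the weights we use satisfy
\begin{equation}\label{weights}
\frac12\iint_{W_P}e^{-q\tilde x}=\frac{e^{-q\tilde x(P)}}{q^2},\qquad
\frac12\iint_{W_P}\Lambda^N\le\frac{\Lambda(P)^N}{N^2(\lambda_*-\omega)^2}.
\end{equation}

Decrease $q$ slightly, keeping $q>m_c$. Step 2, (\ref{vol}) and the Cauchy--Schwarz inequality give $d=O(e^{-q\tilde x})$ on $\Gamma_1$. Move $\Gamma_1$ to the right so that $\sup_{\Gamma_1}|Q|<q^2$. The number
\[
Z_\epsilon=\sup_{\Gamma_1}\frac{|d|}{\Lambda^N+\epsilon e^{-q\tilde x}}
\]
is finite. For large $N$, (\ref{vol}) and (\ref{weights}) give $Z_\epsilon\le\eta Z_\epsilon+C$, with $\eta<1$ and $C$ independent of $\epsilon$. Letting $\epsilon\to0$, we get $d=O(\Lambda^N)$ on $\Gamma_1$.

Finally, choose $\Lambda_N\in(0,1]$ so that $|\Phi_N-K_2|\le1$ on $\{\Lambda\le\Lambda_N\}$. On this set $Q$ is bounded independently of $N$. For $P$ in this set, $Z(P)=\sup_{W_P}|d|/\Lambda^N$ is finite, since $W_P\setminus\Gamma_1$ is bounded. The wedges of the points of $W_P$ lie in $W_P$. So, for large $N$, (\ref{vol}) and (\ref{weights}) give $Z(P)\le\frac12Z(P)+C$, with $C$ independent of $P$. On $\{\Lambda_N\le\Lambda\le1\}$ the assertion holds because $d$ is bounded.
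\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Follow the line $\Lambda=\Lambda_0$, $y<0$, as $\tau\to-\infty$. By Proposition~\ref{rep} with $N=2$ and Lemma~\ref{coef},
\[
\limsup|\phi-b-A\gamma_1\Lambda_0|\le C\Lambda_0^2 .
\]
For small $\Lambda_0$, therefore, $\phi$ does not tend to a vacuum along this line.

The line is timelike, with velocity $\omega/\lambda_b>0$ relative to $K_2$. By (\ref{el}), $\phi$ tends to a vacuum along every timelike line which is parallel to neither incoming kink. So the line is parallel to $K_1$, that is, $\omega/\lambda_b=\tanh\theta$. This is equivalent to $m_b=m_c$.

The limit of $\phi$ along the line is then a value of $K_1$, and lies between $b$ and $a$. Hence $\gamma_1$ has the sign of $a-b$. It also has the sign of $b'-c$. The other equalities of masses follow from the symmetries $t\mapsto-t$ and $x\mapsto-x$, which preserve (\ref{M}).
\end{proof}

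\subsection{Comparison of the two trans-series}

From now on we assume (\ref{M}) and $E\neq\emptyset$. By Theorem~\ref{T1} and a scaling, all four masses equal $1$.

Fix once and for all the profiles $K=K_{bc}$ and $\tilde K=K_{ba}$. Both tend to $b$ at $-\infty$. Write
\[
U=V''(K),\qquad\tilde K(s)\sim\sum_{k\ge0}\kappa_ke^{ks}\quad(s\to-\infty).
\]
Then $\kappa_0=b$, $\kappa_1\ne0$ and
\begin{equation}\label{kap}
(k^2-1)\kappa_k=N_k(\kappa_0,\dots,\kappa_{k-1}).
\end{equation}

For an elastic collision choose coordinates $r=y_++\mathrm{const}$ and $s=-y_-+\mathrm{const}$ so that $K_2=K(r)$ and $K_1=\tilde K(s)$. Equation (\ref{eq}) becomes
\[
\phi_{rr}-2\nu\phi_{rs}+\phi_{ss}=V'(\phi),\qquad\nu=\cosh\theta=\frac{1+v^2}{1-v^2}.
\]
Now $\Lambda$ is a constant multiple of $e^s$. Proposition~\ref{rep} and its mirror image under $x\mapsto-x$ give, for every $N$,
\begin{align}
\phi&=\sum_{k<N}e^{ks}\Psi_k(r)+O(e^{Ns})&&(s\le0,\ r\in\RR),\label{right}\\
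\phi&=\sum_{n<N}e^{nr}\tilde\Psi_n(s)+O(e^{Nr})&&(r\le0,\ s\in\RR).\label{left}
\end{align}
Here $\Psi_0=K$ and $\tilde\Psi_0=\tilde K$, and all the coefficients are bounded. As $r\to+\infty$, $\Psi_k=\mathrm{const}+O(e^{-r})$ and $\Psi_k'$ is bounded. The system (\ref{fk}) takes the form
\begin{equation}\label{hier}
\Psi_k''-2k\nu\Psi_k'+k^2\Psi_k=U\Psi_k+N_k(\Psi_0,\dots,\Psi_{k-1}),\qquad k\ge1 .
\end{equation}

Let $\Delta_M=\prod_{n=0}^{M-1}(\mathsf T-e^{-n})$, where $\mathsf Tf(r)=f(r-1)$. This operator annihilates $e^{nr}$ for $0\le n<M$.

\begin{Lemma}\label{match}
For an elastic collision and all $k,M\ge1$, as $r\to-\infty$,
\[
\Psi_k=\kappa_k+O(e^{r/2}),\qquad\Delta_M\Psi_1=O(e^{(M-1/2)r}).
\]
\end{Lemma}

\begin{proof}
Put $\alpha=e^s$. By (\ref{left}), $\phi-\tilde K(s)=O(e^r)$ and $\Delta_M\phi=O(e^{Mr})$. Inserting (\ref{right}), we find for $0<\alpha\le1$ and $r\le0$
\[
\sum_{k<N}\alpha^k(\Psi_k-\kappa_k)=O(e^r+\alpha^N),\qquad\sum_{k<N}\alpha^k\Delta_M\Psi_k=O(e^{Mr}+\alpha^N).
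\]
If a polynomial of degree less than $N$ is bounded by $\epsilon$ on $(0,\alpha_0]$, then its $k$-th coefficient is at most $C_N\epsilon\alpha_0^{-k}$. Apply this with $\alpha_0=e^{r/N}$, $N=2k$ to the first sum, and with $\alpha_0=e^{Mr/N}$, $N=2M$ to the second.
\end{proof}

We recall the Jost solutions of
\begin{equation}\label{schr}
f''=(\lambda^2+U-1)f .
\end{equation}
Since $U-1=O(e^{-|r|})$, the solutions $f_\pm(r,\lambda)$ which behave like $e^{\mp\lambda r}$ at $\pm\infty$ are holomorphic in $\Re\lambda>-1/2$. We call the kink \emph{reflectionless} if $f_+(\cdot,\lambda)$ and $f_-(\cdot,-\lambda)$ are proportional for all imaginary $\lambda\ne0$. This is the usual notion, and it is invariant under $r\mapsto-r$.

The solution $f_-$ can be continued further. Write $U\sim1+\sum_{j\ge1}u_je^{jr}$ at $-\infty$, and define rational functions $p_n(\lambda)$ by
\begin{equation}\label{frob}
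p_0=1,\qquad n(n+2\lambda)p_n=\sum_{j=1}^nu_jp_{n-j}.
\end{equation}
For $M+2\Re\lambda>0$ and $2\lambda\notin\{-1,-2,\dots\}$ there is a unique solution of (\ref{schr}) of the form
\begin{equation}\label{jost}
f_-(r,\lambda)=e^{\lambda r}\Bigl(\sum_{n<M}p_n(\lambda)e^{nr}+O(e^{Mr})\Bigr).
\end{equation}
Indeed, the remainder solves a Volterra equation on $(-\infty,r]$, with kernel $(1-e^{-2\lambda(r-r')})(U(r')-1)/(2\lambda)$, in the space of functions which are $O(e^{Mr})$. By uniqueness, the solution does not depend on $M$. Thus $f_-$ is meromorphic in $\lambda\in\CC$.

\begin{Proposition}\label{refl1}
If $E$ has an accumulation point in $[0,1)$, then all four kinks in (\ref{H}) are reflectionless.
\end{Proposition}

\begin{proof}
For $2\lambda\notin\mathbb Z$ write
\[
f_+(r,\lambda)=A(\lambda)f_-(r,-\lambda)+R(\lambda)f_-(r,\lambda).
\]
The coefficient $R$ is a Wronskian divided by $2\lambda$, so it is meromorphic in $\Re\lambda>-1/2$.

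Let $\nu$ correspond to a speed in $E$, with $2\nu\notin\mathbb Z$, and take $M>2\nu+1$. By (\ref{hier}), $\Psi_1$ is a nonzero multiple of $e^{\nu r}f_+(r,\nu)$. By (\ref{jost}),
\[
\Delta_M\bigl(e^{\nu r}f_+(r,\nu)\bigr)=R(\nu)\,e^{2\nu r}\prod_{n<M}(e^{-2\nu}-e^{-n})+o(e^{2\nu r}).
\]
The product is not zero, so Lemma~\ref{match} gives $R(\nu)=0$.

These zeros accumulate at a point of $[1,\infty)$. Hence $R\equiv0$, and $K$ is reflectionless. The symmetries $x\mapsto-x$ and $t\mapsto-t$ give the result for the other kinks.
\end{proof}

We use the trace formula for reflectionless potentials \cite{GGKM,DT}. It states the following. Let $\mathsf q$ be real, smooth, exponentially decaying with its derivatives, and reflectionless. Let $-\mu_j^2$, with $\mu_j>0$, be the eigenvalues of $-\partial^2+\mathsf q$, and let $\psi_j$ be the real normalized eigenfunctions. Then
\begin{equation}\label{trace}
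\mathsf q=-4\sum_j\mu_j\psi_j^2 .
\end{equation}

\begin{Lemma}\label{rigid}
If the four kinks in (\ref{H}) are reflectionless, then $V$ is given by (\ref{sg}) on the smallest interval containing $a,b,b',c$.
\end{Lemma}

\begin{proof}
Two of the kinks approach a common vacuum $e$ from opposite sides, and their ranges fill the interval. If $a\ne c$, then $b'=b$ and we take $e=b$. If $a=c$, we take $e=a$ and use Theorem~\ref{T1}.

Let $K$ be either of these two kinks, and $\mathsf q=V''(K)-1$. The lowest eigenvalue is $-1$, with eigenfunction $K'$. By (\ref{trace}), $\mathsf q<0$. On the other hand,
\[
\mathsf q=V'''(e)(K-e)+O((K-e)^2).
\]
The sign of $K-e$ is different for the two kinks, so $V'''(e)=0$. Thus $\mathsf q=O(e^{-2|y|})$ at the end where $K\to e$.

At that end $\psi_j$ is asymptotic to a nonzero multiple of $e^{-\mu_j|y|}$. By (\ref{trace}), all $\mu_j\ge1$, so $-1$ is the only eigenvalue. Now (\ref{trace}) reads
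\[
V''(K)-1=-\frac{4K'^2}{\|K'\|_{L^2}^2}=-\beta^2V(K),\qquad\beta^2=\frac8{\|K'\|_{L^2}^2}.
\]
Together with $V(e)=V'(e)=0$, this gives $V=\beta^{-2}(1-\cos\beta(\phi-e))$ on the range of $K$. Since $\beta^2=-V''''(e)$, the constant is the same for both kinks. As $a-e$ is a multiple of the period, this is (\ref{sg}).
\end{proof}

Proposition~\ref{refl1} and Lemma~\ref{rigid} prove Theorem~\ref{T2}~i).

\subsection{The convolution equation for large $\nu$}\label{borel}

Let $V$ be real analytic. It remains to consider speeds in $E$ which tend to $1$. Zeros of $R$ tending to infinity need not force $R\equiv0$, so we use the first assertion of Lemma~\ref{match} instead.

Let $h(r)=(1+e^{-r})^{-1}$. For $0<\varrho\le1$, let $\cB_\varrho$ be the space of functions holomorphic in $|\Im r|<\varrho$ of the form
\[
f=f^-(1-h)+f^+h+f^0,\qquad f^\pm\in\CC,
\]
with finite norm
\[
\|f\|_\varrho=|f^-|+|f^+|+\sup e^{|\Re r|/2}|f^0(r)|.
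\]
Let $\cB_0$ be the corresponding space of continuous functions on $\RR$. These are algebras, and $\|fg\|_\varrho\le C\|f\|_\varrho\|g\|_\varrho$ with $C$ independent of $\varrho$. By Remark~\ref{kink} we can fix $\varrho>0$ such that $V^{(j)}(K)\in\cB_\varrho$ for all $j$.

Equation (\ref{hier}) can be written as
\begin{equation}\label{S}
2k\nu\Psi_k'-\Psi_k''=S_k,\qquad S_k:=(k^2-U)\Psi_k-N_k(\Psi_0,\dots,\Psi_{k-1}).
\end{equation}
Define
\[
T_k(p)f(r)=\frac1{2k}\int_{-\infty}^rf^0\Bigl(r'+\frac p{2k}\Bigr)\,dr'.
\]
For $|\Im p|<\varrho'\le\varrho$, this operator maps $\cB_{\varrho'}$ to $\cB_{\varrho'-|\Im p|}$ with norm at most $Ce^{|p|}$. For real $p$ the same bound holds on $\cB_0$. We consider the system
\begin{equation}\label{fix}
\Psi_k=\kappa_k+\int_0^\infty e^{-\nu p}\,T_k(p)S_k\,dp,\qquad k\ge1,\qquad\Psi_0=K .
\end{equation}
The integral operator has norm $O(1/\nu)$ on $\cB_0$. So, for each $k$ and all large $\nu$, the first $k$ equations have a unique solution in $\cB_0$. For this solution put $J_k(\nu)=S_k^+$.

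\begin{Remark}\label{equiv}
Let $k$ be fixed and $\nu$ large.

i) If $J_1(\nu)=\dots=J_k(\nu)=0$, the solution of (\ref{fix}) solves (\ref{hier}) up to order $k$.

ii) If $\nu$ corresponds to a speed in $E$, then $J_k(\nu)=0$.
\end{Remark}

Indeed, a solution of (\ref{fix}) has $\Psi_j^-=\kappa_j$, so $S_j^-=0$ by (\ref{kap}). If also $S_j^+=0$, then $S_j=S_j^0$ and
\begin{equation}\label{first}
\Psi_j'(r)=\int_0^\infty e^{-2j\nu\sigma}S_j(r+\sigma)\,d\sigma,
\end{equation}
which implies (\ref{S}). This gives i).

For ii), the coefficients in (\ref{right}) belong to $\cB_0$, with $\Psi_j^-=\kappa_j$, by Lemma~\ref{match}. They satisfy (\ref{first}), because $\Psi_j'$ is bounded at $+\infty$. Since $\Psi_j$ is bounded, (\ref{first}) forces $S_j^\pm=0$. So they solve (\ref{fix}), and ii) follows by uniqueness.

\begin{Proposition}\label{sum}
Let $\Pi=\{p:|\Im p|<\varrho,\ \Re p>-\varrho\}$. For each $k$ and large $\nu$,
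\[
J_k(\nu)=J_k^0+\int_0^\infty e^{-\nu p}\hat J_k(p)\,dp,
\]
where $J_k^0$ is a constant and $\hat J_k$ is holomorphic in $\Pi$, of at most exponential growth. If $J_k$ has zeros tending to $+\infty$, then $J_k(\nu)=0$ for all large $\nu$.
\end{Proposition}

\begin{proof}
Let $\mathcal Y$ be the class of functions $Y(r,p)$, holomorphic for $p\in\Pi$ and $|\Im r|<\varrho-|\Im p|$, such that
\[
\|Y\|_{(B)}=\sup_{p\in\Pi}e^{-B|p|}\,\|Y(\cdot,p)\|_{\varrho-|\Im p|}
\]
is finite for some $B$. The limits $Y^\pm(p)$ are then holomorphic in $\Pi$. The class is closed under multiplication by elements of $\cB_\varrho$, and under convolution in $p$ along the segment $[0,p]$.

We show by induction that $\Psi_k=\kappa_k+\int_0^\infty e^{-\nu p}Y_k\,dp$ with $Y_k\in\mathcal Y$. The expression $N_k$ is a polynomial in $\Psi_1,\dots,\Psi_{k-1}$ with coefficients in $\cB_\varrho$. So the induction hypothesis gives
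\[
N_k=n_k+\int_0^\infty e^{-\nu p}\hat N_k\,dp,\qquad n_k\in\cB_\varrho,\quad\hat N_k\in\mathcal Y .
\]
The Borel transform of (\ref{fix}) is the convolution equation
\begin{multline}\label{conv}
Y_k(p)=T_k(p)\bigl[(k^2-U)\kappa_k-n_k\bigr]\\
+\int_0^pT_k(p-p')\bigl[(k^2-U)Y_k(p')-\hat N_k(p')\bigr]\,dp'.
\end{multline}
On the segment of integration we have
\[
|p-p'|+|p'|=|p|,\qquad|\Im(p-p')|+|\Im p'|=|\Im p| .
\]
Hence the operator acting on $Y_k$ has norm at most $C/(B-1)$ with respect to $\|\cdot\|_{(B)}$. For large $B$, (\ref{conv}) has a solution in $\mathcal Y$. Its Laplace transform, added to $\kappa_k$, solves (\ref{fix}), and the induction is complete.

Taking limits at $r=+\infty$ gives the stated formula, with $\hat J_k=(k^2-1)Y_k^+-\hat N_k^+$.

Suppose that $J_k$ has zeros tending to $+\infty$. By Watson's lemma, $J_k^0$ and all Taylor coefficients of $\hat J_k$ at $0$ vanish, since otherwise the first nonzero term would dominate. Then $\hat J_k\equiv0$ in $\Pi$.
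\end{proof}

\subsection{Analytic structure in $\nu$}

\begin{Proposition}\label{refl2}
If $V$ is real analytic and $\sup E=1$, then all four kinks in (\ref{H}) are reflectionless.
\end{Proposition}

\begin{proof}
By symmetry it suffices to treat $\tilde K$. Write $V''(\tilde K)=1+\sum_{j\ge1}\tilde u_je^{js}$ near $s=-\infty$. Let $\tilde p_k(\lambda)$ be defined by (\ref{frob}) with $\tilde u_j$ in place of $u_j$.

\emph{Step 1: the coefficients for arbitrary $\nu$.}
For every $\nu>1$, elastic or not, let $\Psi_1(r;\nu)$ be the multiple of $e^{\nu r}f_+(r,\nu)$ which tends to $\kappa_1$ at $-\infty$. It exists by the argument of Lemma~\ref{coef}.

For $k\ge2$ the roots $z<z'$ of $z^2-2k\nu z+k^2-1$ are positive. So (\ref{hier}) has a unique solution $\Psi_k(r;\nu)$ bounded at $+\infty$, given by variation of constants, and this solution is bounded on $\RR$. All these functions are holomorphic in $\nu$, and locally uniformly bounded, in a complex neighborhood of $(1,\infty)$.

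By Remark~\ref{equiv} and Proposition~\ref{sum}, every $J_k$ vanishes for large $\nu$. The solution of (\ref{fix}) then solves (\ref{hier}), so it coincides with the one just defined. Therefore
\begin{equation}\label{large}
\Psi_k=\kappa_k+O(e^{r/2})\quad(r\to-\infty),\qquad\text{for all }\nu\text{ large, depending on }k.
\end{equation}

\emph{Step 2: continuation down to $\nu=k/2$.}
Write $K=b+\ell e^r+O(e^{2r})$, with $\ell\ne0$. We prove by induction that
\begin{equation}\label{Ek}
\Psi_k=\kappa_k+\ell\,\tilde p_k(-\nu)\,e^r+O(e^{3r/2})\qquad(r\to-\infty),
\end{equation}
locally uniformly for complex $\nu$ near the interval $(\max(1,k/2),\infty)$. At the same time we show that, for $k\ge3$, $\tilde p_k$ has no pole at $\lambda=-k/2$.

The case $k=0$ is clear. For $k=1$ use $\Psi_1'=\int_r^\infty e^{2\nu(r-r')}(1-U)\Psi_1\,dr'$, together with $u_1\kappa_1=V'''(b)\,\ell\kappa_1=\tilde u_1\ell$.

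Let $k\ge2$, and let $\nu$ be near a real point $\nu_0>1$ with $\nu_0\ge k/2$. By (\ref{kap}), the function $g=\Psi_k-\kappa_k$ satisfies
\[
(\partial_r-z)(\partial_r-z')g=\Sigma:=(U-1)\Psi_k+N_k(\Psi_0,\dots,\Psi_{k-1})-N_k(\kappa_0,\dots,\kappa_{k-1}).
\]
Since $g$ is bounded at $+\infty$,
\begin{equation}\label{green}
g(r)=\frac1{z'-z}\int_r^\infty\bigl(e^{z(r-r')}-e^{z'(r-r')}\bigr)\Sigma(r')\,dr'.
\end{equation}
By the induction hypothesis $\Sigma=O(e^r)$ at $-\infty$. Hence $g=O(e^{\epsilon r})$ for some $\epsilon\in(0,1/2)$, and then
\begin{equation}\label{Sig}
\Sigma=\sigma_k(\nu)e^r+O(e^{(1+\epsilon)r}),\qquad\sigma_k(\nu)=\ell\sum_{j=1}^k\tilde u_j\,\tilde p_{k-j}(-\nu).
\end{equation}
The formula for $\sigma_k$ is obtained by expanding $V'(\phi)-\phi$ to first order in $e^r$ at the formal series $\phi=\tilde K+\ell e^r\sum_j\tilde p_j(-\nu)e^{js}$, and taking the coefficient of $e^{ks}$.

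We have $z'>2$ and $(1-z)(1-z')=k(k-2\nu)$. So $z<1$ exactly when $\nu>k/2$. In that range (\ref{green}) gives
\[
g=\frac{C_k(\nu)}{z'-z}\,e^{zr}+O(e^r),\qquad C_k(\nu)=\int_{\RR}e^{-zr}\,\Sigma(r)\,dr,
\]
and $C_k$ is analytic. As $\nu\to\infty$ we have $z\to0$, so (\ref{large}) implies $C_k(\nu)=0$ for large $\nu$. Thus $C_k$ vanishes identically for $\nu>k/2$.

It follows that $g=O(e^r)$, and so (\ref{Sig}) holds with $\epsilon=1/2$. Inserting this in (\ref{green}) gives
\[
g=\frac{\sigma_k(\nu)}{k(k-2\nu)}\,e^r+O(e^{3r/2}),
\]
which is (\ref{Ek}).

If $k\ge3$, then (\ref{Sig}) is uniform near $\nu=k/2$. Therefore
\[
0=C_k(\nu)=\frac{\sigma_k(\nu)}{1-z}+O(1)\qquad(\nu\downarrow k/2).
\]
So $\sigma_k(k/2)=0$, and $\tilde p_k$ has no pole at $-k/2$. The induction is complete.

\emph{Step 3: the Jost solution is rational in $\lambda$.}
By (\ref{frob}) and Step 2, each $\tilde p_k$ with $k\ge1$ vanishes at $\lambda=\infty$ and has at most simple poles, at $-1/2$ and $-1$. Since $V$ is analytic, the series $\sum\tilde p_k(\lambda)e^{ks}$ converges for $\Re\lambda\ge0$ and $s$ near $-\infty$. So the Jost solution $\tilde f_-$ of the kink $\tilde K$ has the form
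\begin{equation}\label{rat}
e^{-\lambda s}\tilde f_-(s,\lambda)=1+\frac{P_1(s)}{2\lambda+1}+\frac{P_2(s)}{\lambda+1}.
\end{equation}
The functions $P_1$ and $P_2$ are affine combinations of the left side at $\lambda=1$ and $\lambda=2$. Hence they are real analytic on $\RR$ and have finite limits at $+\infty$. By analyticity in $s$, (\ref{rat}) holds on all of $\RR$.

For imaginary $\lambda\ne0$, then, $e^{-\lambda s}\tilde f_-(s,\lambda)$ has a limit at $+\infty$. So $\tilde f_-(\cdot,\lambda)$ is a multiple of $\tilde f_+(\cdot,-\lambda)$, and $\tilde K$ is reflectionless.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2} ii)]
An infinite set $E$ has an accumulation point in $[0,1]$. By Proposition~\ref{refl1} or Proposition~\ref{refl2}, the four kinks are reflectionless. By Lemma~\ref{rigid}, $V$ is given by (\ref{sg}) on an interval, and hence on $\RR$ by analyticity.
\end{proof}

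\appendix
\section{Appendix}

\subsection{Two examples}\label{example}

For $V=1-\cos\phi$, the classical solution
\[
\phi=4\arctan\frac{\sinh\bigl(t\sinh(\theta/2)\bigr)}{v\cosh\bigl(x\cosh(\theta/2)\bigr)}
\]
is an elastic collision of type $(0,-2\pi,0)\to(0,2\pi,0)$. As $x\to+\infty$, its leading term is $4v^{-1}(e^{-y_-}-e^{-y_+})$. The two tails have opposite signs, as Theorem~\ref{T1} requires. Here $U=1-2\cosh^{-2}r$, and $\Psi_1$ is a multiple of $\nu+\tanh r$. This function has an expansion in integer powers of $e^r$, in agreement with Lemma~\ref{match}.

For the $\phi^4$ model, $U=1-\frac32\cosh^{-2}(r/2)$ is also reflectionless. So the property obtained in Propositions~\ref{refl1} and~\ref{refl2} does not by itself characterize sine-Gordon. What excludes this model is the sign in Theorem~\ref{T1}. The tail of the left kink crosses the right kink without changing sign, while an outgoing $\phi^4$ kink would need a tail of the opposite sign.

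\subsection{A useful formula}

Let $g$ be continuous and $\Box g$ locally bounded. Let $e_1,e_2$ be independent null vectors, and let $\mathcal R$ be the parallelogram they span at the point $P$. Then
\begin{equation}\label{par}
g(P)-g(P+e_1)-g(P+e_2)+g(P+e_1+e_2)=\pm\frac12\iint_{\mathcal R}\Box g .
\end{equation}
The sign is $+$ if both vectors point to the past, and $-$ if both point to the right. If $g$ and $\Box g$ decay exponentially in the corresponding cone, we may let $e_1$ and $e_2$ tend to infinity. Only $g(P)$ then remains on the left.

\end{document}
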